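\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Non-cooperative KPP particle systems]{Non-cooperative Fisher--KPP particle systems: the Brunet--Derrida correction in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brunet and Derrida predicted that a pulled front made of individuals, with local carrying capacity $N$, is slower than its linearization by an explicit multiple of $(\log N)^{-2}$, whatever the saturation mechanism. We prove this for locally regulated multitype branching random walks in discrete time, in any space dimension. The regulation may be non-monotone, of infinite range, and dependent on the types and on the past. No comparison principle or duality is required. The proof carries the persistence argument for non-cooperative KPP systems over to a moving box whose length is of order $\log N$.
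\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The following stochastic Ricker model with mutations is typical of the populations considered here. Individuals $\alpha$ have a position $x_\alpha\in\R^d$ and a phenotype $i_\alpha\in\{1,\dots,J\}$. They reach adulthood independently, with probabilities
\[
\exp\Big(-\frac1N\sum_{\beta}C_{i_\alpha,i_\beta}(x_\alpha-x_\beta)\Big),
\]
where the sum runs over the current generation. An adult of type $i$ has a Poisson number of children, with mean $R_i$. Each child takes the type $j$ with probability $\mu_{i,j}$ and then makes a centered Gaussian jump of covariance $2D_j\mathrm{Id}$.

The kernels $C_{i,j}\geq0$ describe competition and $N$ is the order of the carrying capacity. For $N=\infty$, the rescaled densities formally solve a discrete-time analogue of the non-cooperative KPP systems of Girardin \cite{Gir}. Those systems invade empty space at the speed $c^\star$ of their linearization at zero.

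For finite $N$, a density cannot be positive and smaller than one individual, and the front is slower. Brunet and Derrida \cite{BD97,BD01} predicted that the loss of speed is universal: to leading order it equals $(\log N)^{-2}$ times a constant computed from the linearization alone. This has been proved for the noisy Fisher--KPP equation and for branching processes in which only the best $N$ particles are kept. As far as we know, it has remained open for general populations regulated by local competition, which are not monotone, and for such populations in dimension $d\geq2$. We prove it for a large class of them.

\subsection{Notations}

We write $[J]=\{1,\dots,J\}$. The \emph{unit cubes} are the sets $Q_z=z+[-\frac12,\frac12)^d$ with $z\in\Z^d$. If $G$ is a finite family of points of $\R^d\times[J]$, then $|G|$ is its cardinality and $\langle G,f\rangle$ is the sum of $f$ over $G$.

The letter $C$ denotes constants that depend only on the fixed data of the next subsection. In particular, they depend neither on $N$ nor on the small parameter $\eta$ used in the proofs. Constants that also depend on $\eta$ are denoted $C_\eta$. The parameter $\eta$ is always fixed before $N$ is taken large.

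\subsection{Setting of the problem}

We fix integers $d,J\geq1$, a unit vector $\nu\in\R^d$, and constants $A\geq1$ and $\delta\in(0,1)$. For each $i\in[J]$ we fix a random finite family $\Pi_i$ of points of $\R^d\times[J]$. It lists the displacements and types of the children of an adult of type $i$.

For each large $N$, we consider finite generations $(G_n)_{n\geq0}$, adapted, together with their genealogy, to a filtration $(\F_n)$. The generation $G_{n+1}$ is obtained from $G_n$ in two steps.
\begin{enumerate}
\item \emph{Regulation.} Each $\alpha\in G_n$ receives an $\F_{n+1}$-measurable mark $\xi_\alpha\in\{0,1\}$, and is called an \emph{adult} if $\xi_\alpha=1$. We set $q_\alpha=\PP(\xi_\alpha=1\mid\F_n)$.
\item \emph{Reproduction.} Given $\F_n$ and the marks, the adults $\alpha$ produce independent copies of $\Pi_{i_\alpha}$, translated by $x_\alpha$. Their union is $G_{n+1}$.
\end{enumerate}
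The generation $G_0$ is deterministic, lies within distance $A$ of the origin, and satisfies $N^\delta\leq|G_0|\leq AN$. The position of the front in the direction $\nu$ is
\[
X_n=\max_{\alpha\in G_n}\nu\cdot x_\alpha\qquad(\max\emptyset=-\infty).
\]

\subsubsection{Restrictive assumptions}

Let $m_{i,j}(dy)$ be the intensity of the points of type $j$ in $\Pi_i$, and let
\[
\M f(x,i)=\sum_{j}\int f(x+y,j)\,m_{i,j}(dy),\qquad
M(p)=\Big(\int \e^{p\cdot y}m_{i,j}(dy)\Big)_{i,j\in[J]}.
\]

\begin{enumerate}[label=$(H_\arabic*)$]
\item The matrix $M(p)$ is finite and irreducible for all $p\in\R^d$. Moreover $\E\big[\e^{|\Pi_i|/A}\langle\Pi_i,f\rangle\big]\leq A\,\E\langle\Pi_i,f\rangle$ for all $i$ and all $f\geq0$.
\item Let $H(p)$ be the logarithm of the Perron--Frobenius eigenvalue of $M(p)$. Then $H(0)>0$, the function $t\mapsto H(t\nu)/t$ attains its minimum over $(0,+\infty)$ at a point $\theta$, and the Hessian $\Gamma=D^2H(\theta\nu)$ is positive definite.
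\item For every unit cube $Q$ and every $n$,
\[
\sum_{\alpha\in G_n,\ x_\alpha\in Q}q_\alpha\leq AN.
\]
\item For every $\alpha\in G_n$,
\[
q_\alpha\geq g(\rho_n(x_\alpha)),\qquad\text{where}\quad\rho_n(x)=\frac1N\sum_{\beta\in G_n}k(|x-x_\beta|).
\]
Here $k:[0,+\infty)\to[0,+\infty)$ and $g:[0,+\infty)\to(0,1]$ are fixed non-increasing functions, with $k(r)=o(r^{-d-2})$ as $r\to+\infty$ and $g(\rho)\geq1-A\rho$.
\item For every $\F_n$-measurable subfamily $G\subset G_n$,
\[
\PP(\xi_\alpha=1\ \forall\alpha\in G\mid\F_n)\leq\prod_{\alpha\in G}q_\alpha,\qquad
\PP(\xi_\alpha=0\ \forall\alpha\in G\mid\F_n)\leq\prod_{\alpha\in G}(1-q_\alpha).
\]
\end{enumerate}

Some comments on their scope may help.
\begin{itemize}
\item The inequality in $(H_1)$ holds, for large $A$, for bounded families and for Poisson families. The measures $m_{i,j}$ need no regularity, so lattice models are included. A family may contain a copy of the parent, so generations may overlap.
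\item Assumption $(H_3)$ is saturation. Assumption $(H_4)$ says that competition is weak at low density and is never certain to kill.
\item Assumption $(H_5)$ holds for conditionally independent marks. It also holds when the adults of each cube are a uniform sample of prescribed size, independently over the cubes.
\item The regulation is constrained only by inequalities. It need not be monotone, Markovian or translation invariant.
\end{itemize}

\subsubsection{Linear speed and predicted correction}

We set
\[
c^\star=\frac{H(\theta\nu)}{\theta},\qquad\sigma^2=\nu\cdot\Gamma\nu,\qquad
\Delta_N=\frac{\pi^2\theta\sigma^2}{2(\log N)^2}.
\]
The number $c^\star$ is the speed, in the direction $\nu$, of the unregulated process. The number $\Delta_N$ is the correction predicted in \cite{BD97}. Neither depends on the regulation.

\subsection{Main results}

\begin{thm}\label{thm:upper}{\rm[Upper estimate]}
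Assume $(H_1)$--$(H_3)$ and let $\eta>0$. For all large $N$, almost surely,
\[
\limsup_{n\to+\infty}\frac{X_n}{n}\leq c^\star-(1-\eta)\Delta_N.
\]
\end{thm}

\begin{thm}\label{thm:lower}{\rm[Persistence and lower estimate]}
Assume $(H_1)$--$(H_5)$ and let $\eta>0$. There exists $\chi>0$ such that, for all large $N$, with probability at least $1-\exp(-N^\chi)$, the population never dies out and
\[
X_n\geq\big(c^\star-(1+\eta)\Delta_N\big)n-\frac2\theta\log N\quad\text{for all }n\geq0.
\]
\end{thm}

\begin{cor}\label{cor:main}{\rm[Brunet--Derrida correction]}
Assume $(H_1)$--$(H_5)$. As $N\to+\infty$, both
\[
(\log N)^2\Big(c^\star-\liminf_{n\to+\infty}\frac{X_n}n\Big)
\quad\text{and}\quad
(\log N)^2\Big(c^\star-\limsup_{n\to+\infty}\frac{X_n}n\Big)
\]
converge in probability to $\pi^2\theta\sigma^2/2$.
\end{cor}

The corollary is immediate from the two theorems. Since $X_n$ is the support function of the convex hull of the population, it describes the correction to the invaded shape, direction by direction. The dimension enters only through $H$. In particular, the fluctuations that occur along an arbitrarily long front do not change the leading order.

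We do not claim that $X_n/n$ converges for fixed $N$, and we do not obtain the next term of the expansion. Continuous-time models are not covered by the statements above.

\subsection{Related results in the literature}

\subsubsection{Cut-offs, noise and global selection}

The prediction of \cite{BD97} comes from a deterministic equation with a cut-off, for which it was justified in \cite{BeDe,DPK}. Mueller, Mytnik and Quastel \cite{MMQ} proved it for the one-dimensional Fisher--KPP equation with noise, with a finer error term than ours. That equation is scalar and has a comparison principle.

B\'erard and Gou\'er\'e \cite{BG} proved it for the branching random walk in which the $N$ rightmost particles are selected, using a monotone coupling and the barrier estimates of Gantert, Hu and Shi \cite{GHS}. Refinements and variants are in \cite{Mai,Pain}, and multidimensional versions in \cite{BZ}. In all these particle systems, selection is global: the fate of an individual is decided by comparing it with the whole population.

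\subsubsection{Locally regulated populations}

Survival under local competition was studied by Etheridge \cite{Eth} and by Birkner and Depperschmidt \cite{BiDe}. The closest work to ours is that of Maillard and Penington \cite{MP}. For a non-monotone continuous-time model, with competition of possibly infinite range, they prove survival at high density and a shape theorem which recovers the linear shape as $N\to+\infty$. They too combine ideas from the non-local Fisher--KPP equation with a percolation argument. Corollary \ref{cor:main} identifies the first correction to a result of this kind.

\subsubsection{Non-cooperative KPP systems}

Our starting point is the proof of persistence in \cite{Gir}; see also \cite{HR} for the non-local scalar equation and \cite{CW} for traveling waves with non-local dispersal. In that proof, the competition is regarded as a bounded coefficient in a linear cooperative system, and a large box is fixed. If the solution is small in the box, a Dirichlet principal eigenfunction forces it to grow. If it is not small, a Harnack inequality bounds it from below. The solution is never compared with another solution.

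We use the same alternative in a moving box of length $L\approx\theta^{-1}\log N$. The Dirichlet condition costs a speed $\pi^2\sigma^2/(2\theta L^2)\approx\Delta_N$. Two things have to be added.

First, point configurations satisfy no Harnack inequality. We therefore test the population against an approximate \emph{adjoint} eigenfunction, extended to a collar in which it grows even under full competition (Lemma \ref{lem:test}). The alternative then becomes a one-step inequality for a single weighted count (Proposition \ref{prop:inst}).

Second, the same test function works for two slightly different velocities. This produces an oriented percolation, to which the classical contour argument \cite{Dur} applies.

For the upper estimate, the cutting of ancestral lines and the barrier estimate are taken from \cite{BG,GHS}. The additional ingredient, needed because the population size is unbounded, is a first moment estimate on occupied cubes rather than on individuals.

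\subsection{Applications}

\subsubsection{Ricker and Beverton--Holt regulation}

In the opening model, assume that $(R_i\mu_{i,j})$ is irreducible with Perron--Frobenius eigenvalue larger than $1$, and that $D_j>0$ for all $j$. Assume also that $C_{i,j}(x)\leq k(|x|)$, and that $C_{i,j}\geq c>0$ on the ball of radius $\sqrt d$.

Then $M(p)=(R_i\mu_{i,j}\e^{D_j|p|^2})$. Thus $H$ is a convex function of $|p|^2$ with slope at least $\min_jD_j$, which gives $(H_2)$. A cube with $l$ individuals contains on average at most $l\e^{-cl/N}\leq N/c$ adults, which gives $(H_3)$. Assumption $(H_4)$ holds with $g(\rho)=\e^{-\rho}$. For $J=1$ the speed is
\[
2\sqrt{D\log R}\,\Big(1-\frac{\pi^2+o(1)}{2(\log N)^2}\Big),
\]
in every dimension and for every $R>1$, including the values for which the Ricker map is chaotic. The same verification applies if $\e^{-\rho}$ is replaced by $1/(1+\rho)$.

\subsubsection{Demes of bounded size}

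Suppose that, in each unit cube containing more than $N$ individuals, $N$ of them are chosen uniformly to become adults, and that everyone becomes an adult in the other cubes. Then $(H_3)$--$(H_5)$ hold with $k=\mathbf 1_{[0,\sqrt d]}$ and $g(\rho)=\min(1,1/\rho)$.

\section{The linearized process}

We collect here what is needed about the unregulated dynamics. Let $r$ be the positive right eigenvector of $M(\theta\nu)$, normalized by $\max_ir_i=1$. Let
\[
v^\star=\nabla H(\theta\nu),\qquad\Lambda=\frac{\pi^2\sigma^2}{2}.
\]
The minimality of $\theta$ gives $\nu\cdot v^\star=c^\star$. Under $\PP_i$, let $(Y_l,I_l)_{l\geq1}$ be the Markov chain started from $I_0=i$ in which, given $I_{l-1}=i'$, the pair $(Y_l,I_l)$ has the law
\begin{equation}\label{eq:tilt}
\e^{\theta\nu\cdot y-\theta c^\star}\,\frac{r_j}{r_{i'}}\,m_{i',j}(dy).
\end{equation}
We set $S_l=Y_1+\dots+Y_l-lv^\star$.

We use the classical invariance principle for such walks: for each $i$, the process $(L^{-1}S_{\lfloor L^2t\rfloor})_{t\geq0}$ converges in law, as $L\to+\infty$, to a centered Brownian motion $W$ of covariance $\Gamma$. The mean and covariance are identified in \cite{KW}. The functional statement follows from Donsker's theorem, applied to the excursions of $(I_l)$ from a fixed type.

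\begin{lem}\label{lem:mto}
Let $\alpha\in G_n$, $j\geq1$ and $F\geq0$. For a descendant $\beta\in G_{n+j}$ of $\alpha$, let $x_\alpha+lv^\star+s_l(\beta)$ be the position of its ancestor in $G_{n+l}$. Then
\[
\E\Big[\sum_\beta F(s_1(\beta),\dots,s_j(\beta))\,\Big|\,\F_n\Big]
\leq Cq_\alpha\,\E_{i_\alpha}\big[\e^{-\theta\nu\cdot S_j}F(S_1,\dots,S_j)\big].
\]
\end{lem}

\begin{proof}
Condition on the generations successively, starting from the last one, and bound by $1$ the marks of all the ancestors except $\alpha$. This bounds the left-hand side by $q_\alpha$ times the integral of $F$ against a product of $j$ measures $m_{i',i''}$, summed over the types. By \eqref{eq:tilt}, this integral is $\E_{i_\alpha}[\e^{-\theta\nu\cdot S_j}F\,r_{i_\alpha}/r_{I_j}]$.
\end{proof}

Next we define the boxes. Let $\eta>0$ be small. Put $u=\Gamma\nu/\sigma^2$ and $x'=x-(\nu\cdot x)u$. Then $\nu\cdot u=1$, and the Brownian motions $\nu\cdot W$ and $W'$ are independent. Hence the principal eigenvalue of $W$ killed outside the convex body
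\[
\mathsf K=\{x\in\R^d:\ 0\leq\nu\cdot x\leq1,\ |x'|\leq R\}
\]
is $\Lambda+O(R^{-2})$. We fix $R=R(\eta)$ so that it is at most $(1+\eta)\Lambda$. For $L>0$ and $j\in\{1,\dots,5\}$, let
\[
\mathsf U_j=\{x\in\R^d:\ \dist(x,L\mathsf K)<j\eta L\}.
\]

\begin{lem}\label{lem:walk}
There exists $T=T(\eta)$ such that the following holds for all large $L$ and all $i\in[J]$.
\begin{enumerate}[label=\roman*)]
\item If $0\leq\varepsilon\leq\Lambda/(\theta L^2)$, then for all $j\geq0$,
\[
\PP_i\big(\nu\cdot S_l+\varepsilon l\in[0,L]\ \forall l\leq j\big)\leq C_\eta\,\e^{-(1-\eta)\Lambda j/L^2}.
\]
\item Let $n_1=\lfloor TL^2\rfloor$. For all $x\in\mathsf U_1$,
\[
\PP_i\big(x+S_l\in\mathsf U_2\ \forall l\leq n_1,\ x+S_{n_1}\in L\mathsf K\big)\geq\e^{-(1+2\eta)\Lambda n_1/L^2}.
\]
\item There exists an integer $n_2\leq C\eta L$ such that, for all $x\in\mathsf U_4$, with $\PP_i$-probability at least $\e^{-C\eta L}$,
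\[
\max_{l\leq n_2}\dist(x+S_l,L\mathsf K)\leq\tfrac92\eta L
\quad\text{and}\quad
\dist(x+S_{n_2},L\mathsf K)\leq\tfrac12\eta L.
\]
\end{enumerate}
\end{lem}

\begin{proof}
i) From any starting point, $\nu\cdot W$ stays in $[0,1]$ up to time $T$ with probability at most $C\e^{-\Lambda T}$. For large $T$ this is less than $\frac12\e^{-(1-\eta)\Lambda T}$. The drift accumulated in $n_1$ steps is bounded, so it disappears in the scaling limit. Therefore, for large $L$, the walk stays in $[0,L]$ during $n_1$ steps with probability at most $\e^{-(1-\eta)\Lambda T}$, whatever its starting point and type. The Markov property gives the claim.

ii) Start $W$ in the closed $\eta$-neighborhood of $\mathsf K$. With probability at least $1/C_\eta$, it stays in the open $2\eta$-neighborhood up to time $1$ and is then in a fixed small ball around $u/2$. From there, testing against the principal eigenfunction shows that it stays in the interior of $\mathsf K$ up to time $T$ with probability at least $\e^{-(1+\eta)\Lambda T}/C_\eta$. For large $T$, the product of these bounds exceeds $2\e^{-(1+2\eta)\Lambda T}$. The event involved is open and the starting points form a compact set, so the invariance principle applies uniformly.

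iii) Since $\Gamma$ is positive definite, there are $j_0\geq1$ and $r_0\geq3$ such that, for every type $i$ and every unit vector $\omega$,
\[
\PP_i\Big(\omega\cdot S_{j_0}\geq3,\ \max_{l\leq j_0}|S_l|\leq r_0\Big)\geq\frac14.
\]
Split time into rounds of $j_0$ steps. In each round we require this event, with $\omega$ pointing from the current position to the nearest point of $L\mathsf K$, and $\omega$ arbitrary inside $L\mathsf K$.

Let $t$ be the distance to $L\mathsf K$ at the start of a round. If $t\geq r_0^2$, the squared distance at the end is at most $t^2-6t+r_0^2\leq(t-2)^2$. Otherwise, the distance at the end is at most $r_0^2+r_0$. After $\lceil2\eta L\rceil$ rounds, the distance is thus at most $r_0^2+r_0$, and it has never exceeded $4\eta L+r_0$. We take $n_2=j_0\lceil2\eta L\rceil$.
\end{proof}

\section{Concentration and absorbing set}

In this section and the next one, $(H_1)$--$(H_5)$ hold. We first control the fluctuations in one generation.

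\begin{lem}\label{lem:laplace}
Let $f\geq0$ be bounded and let
\[
\mu=\E[\langle G_{n+1},f\rangle\mid\F_n]=\sum_{\alpha\in G_n}q_\alpha\M f(x_\alpha,i_\alpha).
\]
Then
\[
\E\big[\e^{-\langle G_{n+1},f\rangle}\mid\F_n\big]\leq\e^{-(1-A^2\|f\|_\infty)\mu}.
\]
If $\|f\|_\infty\leq1/A$, then also $\E[\e^{\langle G_{n+1},f\rangle}\mid\F_n]\leq\e^{A\mu}$.
\end{lem}

\begin{proof}
Let $f_\alpha$ be the sum of $f$ over the family that $\alpha$ would have as an adult. Given $\F_n$, set $a_\alpha=1-\E\,\e^{-f_\alpha}\in[0,1]$ and $b_\alpha=\E\,\e^{f_\alpha}-1\geq0$. The two expectations to be estimated are those of
\[
\prod_\alpha\big(1-a_\alpha+a_\alpha(1-\xi_\alpha)\big)\quad\text{and}\quad\prod_\alpha(1+b_\alpha\xi_\alpha).
\]
Expanding the products and using $(H_5)$, we bound them by $\exp(-\sum q_\alpha a_\alpha)$ and $\exp(\sum q_\alpha b_\alpha)$. By $(H_1)$,
\[
a_\alpha\geq\E f_\alpha-\E f_\alpha^2\geq(1-A^2\|f\|_\infty)\,\E f_\alpha.
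\]
If $\|f\|_\infty\leq1/A$, then $(H_1)$ also gives $b_\alpha\leq\E[f_\alpha\e^{f_\alpha}]\leq A\,\E f_\alpha$.
\end{proof}

For $\eta L\geq1$, we measure crowding by
\[
\bar\rho_n(x)=\frac1N\sum_{\beta\in G_n}h(x_\beta-x),\qquad
h(y)=\frac1{(1+|y|)^{d+2}}+\frac{(\eta L)^2}{(\eta L+|y|)^{d+2}}.
\]
We have $h\leq2$, $\int h\leq C$, and $h(y)\leq Ch(\tilde y)$ whenever $|y-\tilde y|\leq\sqrt d$. In particular,
\begin{equation}\label{eq:hsum}
\sum_{z\in\Z^d}\ \sup_{y+Q_z}h\leq C\quad\text{for all }y\in\R^d.
\end{equation}

\begin{prop}\label{prop:absorb}
There exists $B\geq2A$, independent of $\eta$, $L$ and $N$, such that for every $n$ and every finite $\mathsf Z\subset\Z^d$,
\[
\PP\big(\bar\rho_{n+1}(z)>B\ \forall z\in\mathsf Z\mid\F_n\big)\leq\e^{-N|\mathsf Z|}.
\]
\end{prop}

\begin{proof}
Let $f=\sum_{z\in\mathsf Z}h(\cdot-z)$. By \eqref{eq:hsum}, $\|f\|_\infty\leq C$. By \eqref{eq:hsum} and $(H_3)$, $\sum_\alpha q_\alpha f(x_\alpha+y)\leq CN|\mathsf Z|$ for every $y$. Integrating in $y$ gives $\E[\langle G_{n+1},f\rangle\mid\F_n]\leq CN|\mathsf Z|$.

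On the event considered, $\langle G_{n+1},f\rangle\geq BN|\mathsf Z|$. We apply Lemma \ref{lem:laplace} to $f/(AC)$, use Markov's inequality, and take $B$ large.
\end{proof}

We say that $z\in\R^d$ is \emph{calm at time $n$} if $\bar\rho_n\leq B$ at the center of every unit cube that meets $z+\mathsf U_5$. In that case $\bar\rho_n\leq CB$ on $z+\mathsf U_5$. This has two consequences.

First, $k(|y|)\leq Ch(y)$, so $(H_4)$ provides $\kappa\in(0,1]$, independent of $\eta$, $L$ and $N$, such that
\begin{equation}\label{eq:kappa}
q_\alpha\geq\kappa\quad\text{whenever }x_\alpha\in z+\mathsf U_5.
\end{equation}
Second, $k(|y|)\leq o(L^{-2})h(y)$ uniformly for $|y|\geq\eta L$, as $L\to+\infty$. Since $\mathsf U_3$ is at distance at least $\eta L$ from the complement of $\mathsf U_4$,
\begin{equation}\label{eq:far}
\rho_n(x)\leq\frac{k(0)}N\,\#\{\beta\in G_n:\ x_\beta\in z+\mathsf U_4\}+o(L^{-2})\quad\text{for }x\in z+\mathsf U_3.
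\end{equation}

\section{Local instability}

We now construct the test function and derive the alternative on which persistence rests. Throughout this section,
\[
\varepsilon=\frac{(1+4\eta)\Lambda}{\theta L^2},\qquad\gamma=\frac{\eta\Lambda}{L^2},\qquad
w_1=v^\star-\varepsilon\nu,\qquad w_2=w_1-L^{-3}\nu.
\]
The function $s$ is equal to $1$ on $\mathsf U_3$, to $\kappa$ on $\mathsf U_5\setminus\mathsf U_3$, and to $0$ elsewhere.

\subsection{An adjoint sub-solution}

\begin{lem}\label{lem:test}
There exists $C_1$, independent of $\eta$, such that for all large $L$ there is a measurable function $\varphi\geq0$ on $\R^d\times[J]$, vanishing for $x\notin\mathsf U_5$, with the following properties.
\begin{enumerate}[label=\roman*)]
\item $\varphi\leq\Phi$, where $\Phi=\e^{\theta(1+6\eta)L}$.
\item $\varphi(x,i)\geq\e^{\theta\nu\cdot x-C_1\eta L}$ for all $x\in\mathsf U_4$ and all $i$.
\item $s\,\M[\varphi(\cdot-w)]\geq(1+2\gamma)\varphi$ for both $w=w_1$ and $w=w_2$.
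\end{enumerate}
\end{lem}

\begin{proof}
For bounded $\psi\geq0$, define
\[
\mathscr P\psi(x,i)=s(x)\min_{w\in\{w_1,w_2\}}\E_i\big[\psi(x+Y_1-w,I_1)\big].
\]
This operator is order-preserving, positively homogeneous and superadditive. Let $f=\mathbf 1_{\mathsf U_1}$. Selecting a minimizing $w$ at each step, we can write
\[
\mathscr P^nf(x,i)=\E_i\Big[f(x_n)\prod_{l<n}s(x_l)\Big],
\]
where the random points $x_l$ satisfy $|x_l-x-S_l|\leq l(\varepsilon+L^{-3})$. For $l\leq n_1$, this error is at most $C_\eta$, which is less than $\eta L/2$ for large $L$.

Put $\lambda=\e^{-(1+2\eta)\Lambda/L^2}$. On the event of Lemma \ref{lem:walk} ii), all the $x_l$ lie in $\mathsf U_3$ and $x_{n_1}\in\mathsf U_1$. On the event of Lemma \ref{lem:walk} iii), all the $x_l$ lie in $\mathsf U_5$ and $x_{n_2}\in\mathsf U_1$. Consequently,
\[
\mathscr P^{n_1}f\geq\lambda^{n_1}f\ \text{ everywhere},\qquad
\mathscr P^{n_2}f\geq\kappa^{n_2}\e^{-C\eta L}\geq\e^{-C\eta L}\ \text{ on }\mathsf U_4,
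\]
with a larger $C$ in the last term.

Define $\psi=\sum_{n=0}^{n_1-1}\lambda^{-n}\mathscr P^nf$. It vanishes outside $\mathsf U_5$, and $\psi\leq n_1\lambda^{-n_1}\leq C_\eta L^2$. Since $n_2<n_1$, we have $\psi\geq\e^{-C\eta L}$ on $\mathsf U_4$. By superadditivity,
\[
\mathscr P\psi\geq\lambda\big(\psi-f+\lambda^{-n_1}\mathscr P^{n_1}f\big)\geq\lambda\psi.
\]

Finally, let $\varphi(x,i)=r_i\e^{\theta\nu\cdot x}\psi(x,i)$. Since $\nu\cdot x\leq(1+5\eta)L$ on $\mathsf U_5$, properties i) and ii) hold for large $L$. By \eqref{eq:tilt},
\[
\M[\varphi(\cdot-w)](x,i)=r_i\e^{\theta\nu\cdot x}\,\e^{\theta(c^\star-\nu\cdot w)}\,\E_i[\psi(x+Y_1-w,I_1)].
\]
As $c^\star-\nu\cdot w\geq\varepsilon$ and $\e^{\theta\varepsilon}\lambda=\e^{2\gamma}\geq1+2\gamma$, property iii) follows.
\end{proof}

\subsection{Growth or abundance}

We now tie the length of the box to the carrying capacity. Let $C_0=13+C_1/\theta$, assume $\eta<\delta/C_0$, and set
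\begin{equation}\label{eq:L}
L=\frac{(1-C_0\eta)\log N}{\theta},\qquad Z^\star=N^\eta\Phi,\qquad
Z_n(z)=\sum_{\alpha\in G_n}\varphi(x_\alpha-z,i_\alpha).
\end{equation}
The threshold $Z^\star$ is much larger than the weight of any one individual. The next proof shows that it is also too small for competition to be felt in $\mathsf U_3$.

\begin{prop}\label{prop:inst}
Let $N$ be large. If $z$ is calm at time $n$ and $Z_n(z)\geq Z^\star$, then
\[
\E[Z_{n+1}(z+w)\mid\F_n]\geq(1+\gamma)Z^\star\quad\text{for }w\in\{w_1,w_2\}.
\]
\end{prop}

\begin{proof}
The left-hand side is $\sum_\alpha q_\alpha\M[\varphi(\cdot-w)](x_\alpha-z,i_\alpha)$.

Assume first that $Z_n(z)\geq2Z^\star/\kappa$. By \eqref{eq:kappa}, $q_\alpha\geq\kappa s(x_\alpha-z)$ for all $\alpha$. By Lemma \ref{lem:test} iii), the sum is at least $\kappa Z_n(z)\geq2Z^\star$.

Assume next that $Z_n(z)<2Z^\star/\kappa$. On $\mathsf U_4$ we have $\nu\cdot x\geq-4\eta L$. By Lemma \ref{lem:test} ii), the number of individuals in $z+\mathsf U_4$ is therefore at most
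\[
\frac2\kappa N^\eta\Phi\,\e^{(4\theta+C_1)\eta L}
=\frac2\kappa N^{\eta+(1-C_0\eta)(1+(C_0-3)\eta)}\leq\frac2\kappa N^{1-2\eta}.
\]
By \eqref{eq:far} and $(H_4)$, $q_\alpha\geq1-o(L^{-2})\geq1-\gamma/2$ whenever $x_\alpha\in z+\mathsf U_3$. Together with \eqref{eq:kappa}, this gives $q_\alpha\geq(1-\gamma/2)s(x_\alpha-z)$ for all $\alpha$. The sum is then at least
\[
(1-\gamma/2)(1+2\gamma)Z_n(z)\geq(1+\gamma)Z^\star.\qedhere
\]
\end{proof}

\section{Spreading speed}

It is enough to prove Theorems \ref{thm:upper} and \ref{thm:lower} for small $\eta$, with $C\eta$ in place of $\eta$ in their conclusions.

\subsection{Upper estimate}

Only $(H_1)$--$(H_3)$ are used in this subsection, and the parameters are chosen differently:
\[
L=\frac{(1+\eta)\log N}\theta,\qquad\varepsilon=\frac{(1-3\eta)\Lambda}{\theta L^2},\qquad
c=c^\star-\varepsilon,\qquad n_0=\lceil L^4\rceil,\qquad\tau=\lceil L^9\rceil.
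\]
Note that $\varepsilon\geq(1-C\eta)\Delta_N$. An individual $\alpha$ is \emph{exceptional} in either of the following cases:
\begin{itemize}
\item it has a child at distance larger than $L^2$;
\item it has a line of descendants, at positions $x_1,\dots,x_{n_0}$, with $\nu\cdot(x_l-x_\alpha)\geq cl$ for all $l\leq n_0$.
\end{itemize}

\begin{lem}\label{lem:exc}
For large $N$, every $\alpha\in G_n$ satisfies
\[
\PP(\alpha\text{ is exceptional}\mid\F_n)\leq q_\alpha N^{-1-\eta/2}.
\]
\end{lem}

\begin{proof}
The first case has probability at most $Cq_\alpha\e^{-L^2}$, by $(H_1)$. In the second case, the sequence $\nu\cdot(x_l-x_\alpha)-cl$ either leaves $[0,L]$ upwards at a first time $j\leq n_0$, or stays in $[0,L]$ up to time $n_0$.

In Lemma \ref{lem:mto}, this sequence becomes $V_l=\nu\cdot S_l+\varepsilon l$, and the weight is $\e^{-\theta V_j+\theta\varepsilon j}$. By Lemma \ref{lem:walk} i), the expected number of such lines is at most $C_\eta q_\alpha$ times
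\[
\e^{-\theta L}\sum_{j=1}^{n_0}\e^{-2\eta\Lambda j/L^2}+\e^{-2\eta\Lambda n_0/L^2}
\leq n_0N^{-1-\eta}+\e^{-2\eta\Lambda L^2}.\qedhere
\]
\end{proof}

Given $n$ and $z\in\Z^d$, let $\mathsf D_{n,z}$ be the set of $y\in\Z^d$ such that $Q_{z+y}$ contains a member of $G_{n+\tau}$ whose ancestor in $G_n$ lies in $Q_z$. Let
\[
\zeta=\frac{\eta\log N}{4\varepsilon\tau}.
\]
This number is of order $L^{-6}$, and $\e^{\zeta\varepsilon\tau}=N^{\eta/4}$.

\begin{prop}\label{prop:block}
For large $N$, all $n$ and all $z$,
\[
\E\Big[\sum_{y\in\mathsf D_{n,z}}\e^{\zeta\nu\cdot y}\,\Big|\,\F_n\Big]\leq\e^{\zeta(c+2\eta\varepsilon)\tau}.
\]
\end{prop}

\begin{proof}
Let $P(y)=\PP(y\in\mathsf D_{n,z}\mid\F_n)$. The matrices $M(p)$ are bounded for $|p|=3$. Using $p=3y/|y|$ and $(H_3)$, a first moment bound gives $P(y)\leq NC^\tau\e^{-3|y|}$. Thus, for a large constant $C_2$, the points with $|y|>C_2\tau$ contribute at most $\e^{-\tau}\leq\e^{\zeta c\tau}$ in total.

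There remain at most $C\tau^d$ points, and $1+C\tau^d\leq N^{\eta^2/4}=\e^{\zeta\eta\varepsilon\tau}$. It is therefore enough to prove that each of them satisfies
\begin{equation}\label{eq:each}
P(y)\,\e^{\zeta\nu\cdot y}\leq\e^{\zeta(c+\eta\varepsilon)\tau}.
\end{equation}
This is trivial if $\nu\cdot y\leq(c+\eta\varepsilon)\tau$.

If $\nu\cdot y\geq c^\star\tau+L^2$, Lemma \ref{lem:mto} and $(H_3)$ give $P(y)\leq CN\e^{-\theta(\nu\cdot y-c^\star\tau)}$. The left-hand side of \eqref{eq:each} is then at most
\[
CN^{1+\eta/4}\e^{-(\theta-\zeta)L^2}\e^{\zeta c\tau}\leq\e^{\zeta c\tau}.
\]

Assume finally that $(c+\eta\varepsilon)\tau<\nu\cdot y<c^\star\tau+L^2$. Let $E$ be the event that one of the generations $n,\dots,n+\tau-1$ has an exceptional member within distance $\tau L^2+\sqrt d$ of $z$. By Lemma \ref{lem:exc} and $(H_3)$,
\[
\PP(E\mid\F_n)\leq C\tau(\tau L^2)^dN^{-\eta/2}\leq N^{-\eta/3}.
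\]

Suppose that $E$ does not occur, and consider a line of descent $x_0,\dots,x_\tau$ with $x_0\in Q_z$. By induction, its steps have length at most $L^2$ and none of its first $\tau$ members is exceptional. So for each $l\leq\tau-n_0$ there is $l'\in(l,l+n_0]$ with $\nu\cdot(x_{l'}-x_l)<c(l'-l)$. Chaining these inequalities until fewer than $n_0$ steps remain, we get
\[
\nu\cdot(x_\tau-x_0)\leq c\tau+(L^2+|c|)n_0.
\]
The last term is $O(L^6)$, whereas $\eta\varepsilon\tau$ is of order $L^7$. Hence $y\notin\mathsf D_{n,z}$.

This shows that $P(y)\leq N^{-\eta/3}$. The left-hand side of \eqref{eq:each} is at most $N^{-\eta/3+\eta/4}\e^{\zeta L^2}\e^{\zeta c\tau}\leq\e^{\zeta c\tau}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\Sigma_n$ be the sum of $\e^{\zeta\nu\cdot z}$ over the cubes $Q_z$ that contain a member of $G_n$. It has finite expectation by $(H_1)$, and $\e^{\zeta X_n}\leq C\Sigma_n$. By Proposition \ref{prop:block},
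\[
\E\Sigma_{n+\tau}\leq\e^{\zeta(c+2\eta\varepsilon)\tau}\,\E\Sigma_n\quad\text{for all }n.
\]
So $\e^{-\zeta(c+2\eta\varepsilon)n}\E\Sigma_n$ is bounded in $n$. By Markov's inequality, $\PP(X_n>(c+3\eta\varepsilon)n)$ is summable. The Borel--Cantelli lemma gives
\[
\limsup_{n\to+\infty}\frac{X_n}n\leq c^\star-(1-3\eta)\varepsilon\leq c^\star-(1-C\eta)\Delta_N.\qedhere
\]
\end{proof}

\subsection{Lower estimate}

We return to the parameters of Section 4, with $L$ given by \eqref{eq:L}. They satisfy $\varepsilon+L^{-3}\leq(1+C\eta)\Delta_N$.

A \emph{site} is a pair $(a,b)$ of nonnegative integers. Its \emph{time} is $n=a+b$, its \emph{center} is
\[
z=-Lu+aw_1+bw_2,
\]
and its \emph{successors} are $(a+1,b)$ and $(a,b+1)$. A site is \emph{calm} if its center is calm at its time. It is \emph{occupied} if $Z_n(z)\geq Z^\star$. A site of time $n\geq1$ is \emph{deficient} if
\[
\E[Z_n(z)\mid\F_{n-1}]\geq(1+\gamma)Z^\star\quad\text{and}\quad Z_n(z)<Z^\star.
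\]
It is \emph{bad} if it is deficient or not calm. Proposition \ref{prop:inst} says that if a site is occupied and calm, then so is each of its successors that is not bad.

The site $(0,0)$ is calm, because $\bar\rho_0\leq2A\leq B$. It is also occupied. Indeed, $Lu\in L\mathsf K$, so $x_\alpha+Lu\in\mathsf U_4$ for all $\alpha\in G_0$. By Lemma \ref{lem:test} ii) and $\eta<\delta/C_0$,
\[
Z_0(-Lu)\geq N^\delta\e^{\theta(L-A)-C_1\eta L}\geq\e^{-\theta A}N^{\delta-(6+C_1/\theta)\eta}\,\Phi\geq Z^\star.
\]

Bad sites are not independent, but the following bound is all that the contour argument requires.

\begin{prop}\label{prop:bad}
For large $N$ and every finite set $\mathsf S$ of sites of positive times,
\[
\PP(\text{all the sites of }\mathsf S\text{ are bad})\leq\exp\big(-N^{\eta/2}|\mathsf S|\big).
\]
\end{prop}

\begin{proof}
Whether a site of time $n$ is bad is decided by $\F_n$. By successive conditioning, it suffices to prove the bound conditionally on $\F_n$, for a set of sites of time $n+1$.

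The centers of the sites of a given time lie on a line, with spacing $L^{-3}$, and $\mathsf U_5$ has diameter at most $C_\eta L$. So each unit cube meets $z+\mathsf U_5$ for at most $C_\eta L^4$ of these centers $z$. Let $\maths'$ be a set of sites of time $n+1$.

Suppose that no site of $\mathsf S'$ is calm. For each site, choose a cube witnessing this. There are at most $(C_\eta L^d)^{|\mathsf S'|}$ possible choices, and each involves at least $|\mathsf S'|/(C_\eta L^4)$ distinct cubes. By Proposition \ref{prop:absorb}, the conditional probability of this event is at most
\[
(C_\eta L^d)^{|\mathsf S'|}\exp\big(-N|\mathsf S'|/(C_\eta L^4)\big).
\]

Consider now the event that all the sites of $\mathsf S'$ are deficient. The condition on their conditional means is $\F_n$-measurable, so we may assume that it holds. Let $f=t\sum_z\varphi(\cdot-z)$, the sum running over their centers. By the overlap bound, we can take $t=\gamma/(C_\eta L^4\Phi)$ and ensure that $A^2\|f\|_\infty\leq\gamma/4$. On the event considered, $\langle G_{n+1},f\rangle<t|\mathsf S'|Z^\star$. By Lemma \ref{lem:laplace}, its conditional probability is at most
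\[
\exp\Big(t|\mathsf S'|Z^\star\big[1-(1-\gamma/4)(1+\gamma)\big]\Big)
\leq\exp\big(-\tfrac12t\gamma Z^\star|\mathsf S'|\big)
\leq\exp\big(-N^\eta|\mathsf S'|/(C_\eta L^8)\big).
\]

If all the sites of $\mathsf S$ are bad, one of these two events occurs for a subset $\mathsf S'$ with $|\mathsf S'|\geq|\mathsf S|/2$. There are at most $2^{|\mathsf S|}$ subsets, and $L\leq C\log N$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\mathsf C$ consist of $(0,0)$ and of the sites reached from it by a chain of successors none of which is bad. All the sites of $\mathsf C$ are occupied.

Suppose that $\mathsf C$ is finite. The outer boundary of the union of the unit squares centered at its sites is a circuit of the dual lattice, which contains the left side of the square at $(0,0)$. Let $\ell\geq4$ be its length. Half of its edges are right or top sides of squares of $\mathsf C$. The site on the other side of such an edge is a successor of a site of $\mathsf C$ and is not in $\mathsf C$, so it is bad. Each bad site is obtained from at most two edges. The circuit thus determines at least $\ell/4$ distinct bad sites.

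There are at most $3^\ell$ such circuits of length $\ell$. By Proposition \ref{prop:bad},
\[
\PP(\mathsf C\text{ is finite})\leq\sum_{\ell\geq4}3^\ell\exp\big(-N^{\eta/2}\ell/4\big)\leq\exp(-N^{\eta/3}).
\]

If $\mathsf C$ is infinite, it contains a site of every time $n$. Let $z$ be the center of this site. Since $Z_n(z)>0$, some member of $G_n$ lies in $z+\mathsf U_5$. Therefore
\[
X_n\geq\nu\cdot z-5\eta L\geq(c^\star-\varepsilon-L^{-3})n-2L
\geq\big(c^\star-(1+C\eta)\Delta_N\big)n-\frac2\theta\log N.\qedhere
\]
\end{proof}

\end{document}
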